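# Steiner Point Removal with Optimal Expected Distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Steiner Point Removal problem, an edge-weighted network $G$ with $k$ terminals must be replaced by a minor $H$ whose only vertices are the terminals, and whose distances approximate those of $G$. For general graphs, the best bound known on the distortion is $O(\log k)$, both for a single minor and in expectation over a random minor.

Our main contribution is that every network admits a random minor with expected distortion $O(\sqrt{\log k})$. No analysis that bounds the stretch of each edge separately can reach this bound. We instead reroute shortest paths through a sparse random set of bridges between the parts of a partition.

Our second contribution is a matching lower bound: the $\Omega(\sqrt{\log k})$ bound of Chen and Tan for a single minor holds also in expectation. The optimal expected distortion is thus $\Theta(\sqrt{\log k})$.

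## 1 Introduction

A vertex sparsifier is a small network that stands in for a large one, as far as a few designated vertices are concerned. The central question is how its size trades off against its quality. Krauthgamer and Rika [KR20] studied this tradeoff for cuts in planar graphs, and connected it to the tradeoff for distances when the sparsifier must be a minor. We consider the extreme point of the latter tradeoff in general graphs, where no vertex other than the terminals may remain.

Throughout, a *$k$-terminal network* $G=(V,E,T,\ell)$ is a connected undirected graph with edge lengths $\ell:E\to(0,\infty)$ and a set $T\subseteq V$ of $k\ge2$ terminals. Its shortest-path metric is denoted $d_G$.

**Definition 1.1 (Terminal Minor).** A *terminal minor* of $G$ is a minor $H$ with vertex set $T$, in which each terminal lies in its own branch set, equipped with edge lengths such that $d_H(s,t)\ge d_G(s,t)$ for all $s,t\in T$. A distribution over terminal minors has *expected distortion* $q$ if
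$$\forall s,t\in T,\qquad \mathbb E\,[d_H(s,t)]\le q\cdot d_G(s,t).$$
When the distribution consists of one minor, we call $q$ its *distortion*.

Minimizing $q$ is the Steiner Point Removal (SPR) problem, introduced by Gupta [Gup01]. The first polylogarithmic bound for general graphs was for the randomized version, where Englert et al. [EGK+14] obtained expected distortion $O(\log k)$. A sequence of works [KKN15, Che18, Fil19] then reached $O(\log k)$ with a single minor. In the other direction, Chen and Tan [CT24] proved that a single minor can require distortion $\Omega(\sqrt{\log k})$. To our knowledge, no $o(\log k)$ upper bound was known for either version.

**Our approach.** Earlier algorithms for general graphs partition $G$ into connected cells, and bound the cost of following a shortest path from cell to cell. We let the cells be larger, so that a path crosses fewer of them. Each crossing may then be expensive. However, we arrange that this happens only where the cells are few compared to the local traffic. In such regions we can afford to add shortcuts, and the path need not be followed at all.

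### 1.1 Main Results and Techniques

**Theorem 1.2.** *Every $k$-terminal network admits a distribution over terminal minors with expected distortion $O(\sqrt{\log k})$.*

**Theorem 1.3.** *For every $k$ there is a $k$-terminal network in which every distribution over terminal minors has expected distortion $\Omega(\sqrt{\log k})$.*

These theorems settle the randomized version of SPR up to a constant factor; see Table 1. They do not settle the worst-case distortion of a single minor, which remains between $\Omega(\sqrt{\log k})$ and $O(\log k)$. They do show that a stronger lower bound for that version cannot come from averaging over a fixed distribution of terminal pairs.

| Guarantee | Distortion | Reference |
|---|---|---|
| Single minor | $O(\log k)$ | [Fil19] |
| In expectation | $O(\log k)$ | [EGK+14] |
| In expectation | $O(\sqrt{\log k})$ | Theorem 1.2 |
| Single minor | $\Omega(\sqrt{\log k})$ | [CT24], lower bound |
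| In expectation | $\Omega(\sqrt{\log k})$ | Theorem 1.3, lower bound |

*Table 1: Known and new bounds for SPR in general graphs.*

The upper bound has two ingredients. Let $b\approx\sqrt{\log k}$, and measure lengths near a vertex in units of its distance to $T$.

**A partition with heavy cells.** We grow cells from the terminals using random head starts, so that a path of unit length meets $O(b)$ cells on average. A vertex may end up at distance as large as $O(b)$ from the terminal of its cell. Following the path would therefore cost $O(b^2)=O(\log k)$, which is no gain. The new property is the following.

- If a vertex is at distance $r$ from the terminal of its cell, then this cell has a weight that exceeds the traffic near the vertex by a factor $e^{b(r-O(1))}$. The total weight is comparable to the total traffic; see Theorem 3.1.

**Bridges between cells.** Where $r=O(1)$, following the path costs only $O(b)$. Where $r$ is large, we sample short paths and turn each one into a bridge that makes two cells adjacent.

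- The sample is sparse compared to the local traffic, so bridges rarely interfere with anything. Yet it is dense enough to provide about $e^{br/2}$ bridges per cell. A girth argument then connects the ends of most paths by $O(b/r)$ bridges, each of cost $O(r)$; see Theorem 4.1.

**Additional results.** Theorem 1.2 has two immediate consequences for fixed minors.

**Corollary 1.4.** *In every $k$-terminal network:*

1. *For every distribution over terminal pairs, some terminal minor has average distortion $O(\sqrt{\log k})$.*
2. *There are $O(\log k)$ terminal minors, such that every pair has distortion $O(\sqrt{\log k})$ in at least one of them.*

*Proof.* The first item follows by averaging. For the second, draw $\lceil 2\log_2k\rceil$ independent minors. By Markov's inequality, each one serves a given pair with probability at least $1/2$, so the expected number of unserved pairs is less than $1$. ∎

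### 1.2 Edges vs. Distances

The bound of [EGK+14] is obtained from a random map $f:V\to T$ that fixes $T$ and satisfies $\mathbb E\,d_G(f(u),f(v))\le O(\log k)\cdot\ell(uv)$ for every edge. Any such guarantee bounds the integrality gap of the metric relaxation of $0$-extension, and Schwartz and Tur [ST21] proved that this gap is $\Omega(\log^{2/3}k)$. Theorem 1.2 is thus out of reach of an edge-by-edge analysis.

**Comparison with previous techniques.** Several of our tools are borrowed.

- Growing cells from the terminals one scale at a time is common to [EGK+14, KKN15, Che18], and exponential head starts come from [MPX13, MPVX15].
- Bridges are counted as in the greedy spanner [ADD+93], and the sampling argument is in the spirit of [KKT95].
- Allowing clusters of larger radius to have more edges is an idea from the hopsets of Ben-Levy and Parter [BP20].

In a hopset the paths may overlap freely, whereas in a minor a new path destroys the cells that it crosses. Our weights are designed to make this damage negligible at all scales simultaneously. The lower bound uses the instance of [CT24], analyzed by a counting argument in its cycle space.

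### 1.3 Related Work

**Distance sparsification.** For trees, the optimal distortion is $8$ [Gup01, CXKR06], and graphs that exclude a fixed minor admit constant distortion [CCL+24]. If non-terminals may remain, then $O(k^4)$ vertices suffice to preserve distances exactly [KNZ14]. Intermediate tradeoffs appear in [CGH16].

**Cut and flow sparsification.** Random maps with small stretch on every edge yield flow sparsifiers [EGK+14], and limits on contraction-based flow sparsifiers with additional vertices are proved in [CTY26]. Our guarantee concerns only terminal pairs, and we make no claim about flows.

### 1.4 Preliminaries

Set $b:=\max\{3,\lceil\sqrt{\ln k}\rceil\}$, so that $k\le e^{b^2}$. All constants hidden by $O(\cdot)$ are absolute.

A *terminal partition* is a map $f:V\to T$ that fixes $T$, such that each *cell* $f^{-1}(t)$ is connected. It defines a terminal minor $H_f$, in which $s$ and $t$ are joined by an edge of length $d_G(s,t)$ whenever their cells are adjacent in $G$.

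There are finitely many terminal partitions. By the minimax theorem, Theorem 1.2 thus follows from the next statement.

**Theorem 1.5.** *Assign a mass $\mu(s,t)\ge0$ to every terminal pair, and let $D:=\sum_{\{s,t\}}\mu(s,t)\,d_G(s,t)$. There is a random terminal partition whose minor $H$ satisfies*
$$\mathbb E\sum_{\{s,t\}}\mu(s,t)\,d_H(s,t)\le O(b)\cdot D .$$

We fix $\mu$ throughout Sections 2–4.

We often *split* a path *at length $\rho$*, by repeatedly removing its longest prefix of length at most $\rho$, together with the edge that follows it. A path of length at most $L\rho$ yields at most $L+1$ subpaths, which together cover its vertices.

The following lemma is standard, see [MPVX15].

**Lemma 1.6.** *Let $a_1,\dots,a_n$ be reals, and let $Y_1,\dots,Y_n$ be independent exponential variables of rate $\beta$. The probability that more than $m$ of the values $a_t+Y_t$ are within $c$ of their maximum is at most $(1-e^{-\beta c})^m$.*

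*Proof.* Condition on the indices of the $m$ largest values and on all the remaining values, and let $z$ be the largest of the latter. The $m$ excesses over $z$ are independent. By memorylessness, each stochastically dominates an exponential variable of rate $\beta$. The event requires all of them to be at most $c$. ∎

## 2 Decomposition into Pieces

In this section we break the shortest paths between terminals into pieces, each of which lives at a single scale.

Let $\delta(v):=d_G(v,T)$. Given $\theta\in[0,1)$, define for $i\in\mathbb Z$
$$\rho_i:=2^{i+\theta},\qquad V_i:=\{v:\ \rho_{i-1}<\delta(v)\le\rho_i\}.$$
A vertex $v\in V_i$ has *level* $i$, and we write $\rho(v):=\rho_i$. Terminals have level $-\infty$ and $\rho(t):=0$. Let $d_i$ be the shortest-path metric of the induced subgraph $G[V_i]$.

For every pair with $\mu(s,t)>0$, fix a shortest $s$–$t$ path $Q_{st}$. Break its non-terminal vertices into maximal runs of equal level, and split each run of level $i$ at length $\rho_i$. We call the resulting subpaths *pieces*, and give each piece $P$ the mass $\mu(P):=\mu(s,t)$. Pieces of different pairs are considered distinct. Let $m_i$ be the total mass of the pieces of level $i$.

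**Lemma 2.1.** *There is $\theta$ for which $\Lambda:=\sum_i\rho_im_i\le 7D$.*

*Proof.* Choose $\theta$ uniformly at random, and sum $\rho(\cdot)$ over the pieces of one path $Q_{st}$.

A piece of level $i$ that is not last in its run has, together with the following edge, length more than $\rho_i$. Such pieces contribute at most $d_G(s,t)$.

Charge the last piece of each run to the edge $uv$ that enters the run, where $v$ is the first vertex of the run. The charge is $\rho(v)\le2\delta(v)$, and it occurs only if $u$ and $v$ have different levels. If $\ell(uv)\ge\delta(v)/2$, the charge is at most $4\ell(uv)$. Otherwise, the levels differ with probability at most
$$|\log_2\delta(u)-\log_2\delta(v)|\le 3\ell(uv)/\delta(v),$$
and the expected charge is at most $6\ell(uv)$. Hence $\mathbb E\,\Lambda\le7D$. ∎

Fix such $\theta$. If there are no pieces, then every $Q_{st}$ survives in every $H_f$ and Theorem 1.5 is trivial, so we assume otherwise.

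**Definition 2.2 (Load).** The *load* $\lambda(v)$ of $v\in V_i$ is the total mass of the level-$i$ pieces that contain a vertex $u$ with $d_i(u,v)\le2\rho_i$.

**Lemma 2.3.** *There is a set of centers $Z_i\subseteq V_i$ with $\sum_{z\in Z_i}\lambda(z)\le m_i$, such that every $v\in V_i$ has a center $z$ with $d_i(v,z)\le5\rho_i$ and $\lambda(z)\ge\lambda(v)$.*

*Proof.* Scan $V_i$ by decreasing load, and select a vertex if no earlier center is within $d_i$-distance $5\rho_i$ of it. Pieces have length at most $\rho_i$, so no piece is counted in the load of two centers. ∎

## 3 A Partition with Heavy Cells

We describe a terminal partition by a spanning forest $F$ of $G$, each of whose trees contains exactly one terminal, its root. The *root path* of $v$ is its path in $F$ to the root, which we denote $f(v)$. The *depth* $R(v)$ is the length of this path. Let $N(P)$ be the number of cells that meet a piece $P$.

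**Theorem 3.1 (Heavy Cells).** *There are a random forest $F$, in which levels do not increase toward the roots, and random weights $w_{i,t}>0$ with sums $W_i:=\sum_{t\in T} w_{i,t}$, that satisfy the following. Items 1 and 2 hold in every outcome.*

1. *$R(v)\le10b\,\rho(v)$ for every vertex $v$.*
2. *$w_{i,f(v)}\ge\lambda(v)\cdot e^{\,b(R(v)/\rho_i-7)}$ for every $v\in V_i$.*
3. *$\mathbb E\sum_i\rho_iW_i\le14\Lambda$.*
4. *$\mathbb E\,[N(P)^2]=O(b^2)$ for every piece $P$.*

Here $i$ ranges over all integers from the lowest level $j_0$ of a non-terminal to the highest one.

The difficulty is in item 2. A cell that grew far at one level may block the way from a heavily loaded vertex of a later level to its nearby terminal. We therefore let every center lend its load, already at all earlier levels, to whichever cell currently holds its path to $T$. In addition, each cell retains part of its weight from one level to the next.

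### 3.1 Construction of the Partition

For each center $z\in Z_i$, fix a shortest path from $T$ to $z$, called its *ray*. Along each edge of the ray, $\delta$ increases by exactly the length of the edge. For $j\le i$, let $a_j(z)$ be the last vertex of the ray whose level is below $j$.

Initially $f(t)=t$, $R(t)=0$ and $w_{j_0-1,t}=0$ for all $t\in T$. For $j=j_0,j_0+1,\dots$, we extend the forest to $V_j$ in two steps.

**Weights.** For each $t\in T$, draw an independent exponential variable $Y'_{j,t}$ of rate $2b$, and let $Y_{j,t}:=\min\{Y'_{j,t},2b\}$. Define
$$\bar w_{j,t}:=e^{-b}w_{j-1,t}+\sum_{i\ge j}\ \sum_{z\in Z_i:\ f(a_j(z))=t}\lambda(z),\qquad \bar W_j:=\sum_t\bar w_{j,t},$$
$$w_{j,t}:=e^{bY_{j,t}}\Big(\bar w_{j,t}+\frac{\bar W_j}{k}\Big),\qquad X_{j,t}:=\frac1b\ln w_{j,t}.$$
Since some piece exists, $\bar W_j>0$ for all $j\ge j_0$. We call $X_{j,t}$ the *head start* of $t$. Head starts have three properties:
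$$X_{j+1,t}\ge X_{j,t}-1, \tag{1}$$
$$X_{j,f(a_j(z))}\ge \tfrac1b\ln\lambda(z)\qquad\text{for every center $z$ of level at least $j$}, \tag{2}$$
$$X_{j,s}-X_{j,t}\le4b\qquad\text{for all } s,t\in T. \tag{3}$$
The first two are immediate. The third holds because $w_{j,s}/w_{j,t}\le2ke^{2b^2}\le e^{4b^2}$.

**Growth.** For $v\in V_j$ and $t\in T$, consider all paths that start at a vertex $u$ of level below $j$ with $f(u)=t$, continue inside $V_j$, and end at $v$. Let $D_j(t,v)$ be the minimum, over these paths, of $R(u)$ plus the length of the path. It is finite for some $t$, as seen by following a shortest path from $T$ to $v$.

Let $f(v)$ be the terminal that maximizes the *score*
$$X_{j,t}-D_j(t,v)/\rho_j ,$$
breaking ties by a fixed order of $T$. Set $R(v):=D_j(f(v),v)$, and let the parent of $v$ be its predecessor on a path attaining this minimum.

The parent lies in the same cell as $v$. This is clear if its level is below $j$. If it lies in $V_j$, then any terminal that beats $f(v)$ at the parent would also beat it at $v$. Hence we obtain a forest, and $R$ is its depth function.

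For every vertex $v$ of level at most $j$, write $g_j(v):=X_{j,f(v)}-R(v)/\rho_j$. If $v\in V_j$, and $u$ is a neighbor of $v$ of level at most $j$, then $D_j(f(u),v)\le R(u)+\ell(uv)$, and therefore
$$g_j(v)\ge g_j(u)-\ell(uv)/\rho_j. \tag{4}$$

### 3.2 Proof of Theorem 3.1

**Depth.** Let $v\in V_j$, and let $u$ be the last vertex of level below $j$ on a shortest path from $T$ to $v$. Applying (4) along this path gives $g_j(v)\ge g_j(u)-1$. By (3) and induction on the level,
$$R(v)\le R(u)+(4b+1)\rho_j\le 5b\rho_j+(4b+1)\rho_j\le10b\rho_j .$$

**Heaviness.** Fix a center $z\in Z_i$ with $\lambda(z)>0$, and let $\alpha:=\frac1b\ln\lambda(z)$. Write $a_j:=a_j(z)$ for $j\le i$, and $a_{i+1}:=z$. We follow the potential
$$\Psi_j(v):=R(v)-\delta(v)-\rho_j\,(X_{j,f(v)}-\alpha)=\rho_j\,(\alpha-g_j(v))-\delta(v)$$
along the ray of $z$.

- The vertex $a_{j_0}$ is a terminal, so (2) gives $\Psi_{j_0}(a_{j_0})\le0$.
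- The ray vertices after $a_j$ and up to $a_{j+1}$ lie in $V_j$. Along each of these edges, $\rho_jg_j$ drops by at most the edge length by (4), while $\delta$ grows by exactly this amount. Hence $\Psi_j(a_{j+1})\le\Psi_j(a_j)$.
- Let $j<i$ and $t:=f(a_{j+1})$. By (2) we have $X_{j+1,t}-\alpha\ge0$. Together with (1), this gives
$$\rho_{j+1}(X_{j+1,t}-\alpha)\ge\rho_j(X_{j+1,t}-\alpha)\ge\rho_j(X_{j,t}-\alpha)-\rho_j .$$
Hence $\Psi_{j+1}(a_{j+1})\le\Psi_j(a_{j+1})+\rho_j$.

Altogether $\Psi_i(z)\le\sum_{j<i}\rho_j\le\rho_i$. Since $\delta(z)\le\rho_i$, we get $g_i(z)\ge\alpha-2$.

Now let $v\in V_i$ have positive load, and take its center $z$ from Lemma 2.3. By (4),
$$g_i(v)\ge g_i(z)-5\ge\tfrac1b\ln\lambda(v)-7,$$
which is item 2. For vertices of zero load, item 2 is trivial.

**Total weight.** We have $\mathbb E\,e^{bY_{j,t}}\le2$, and $Y_{j,t}$ is independent of the earlier levels. By Lemma 2.3,
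$$\mathbb E\,W_j\le4\,\mathbb E\,\bar W_j\le4e^{-b}\,\mathbb E\,W_{j-1}+4\sum_{i\ge j}m_i .$$
Multiply by $\rho_j$ and sum over $j$, using $\sum_{j\le i}\rho_j\le2\rho_i$. The quantity $\Sigma:=\mathbb E\sum_j\rho_jW_j$ then satisfies $\Sigma\le8e^{-b}\Sigma+8\Lambda$. Since $b\ge3$, item 3 follows.

**Crossings.** Let $P$ be a piece of level $j$, and condition on the earlier levels. The score of $t$ at a vertex is then a fixed number plus $Y_{j,t}$.

Split $P$ at length $\rho_j/b$ into at most $b+1$ subpaths. If the cell of $t$ meets a subpath, then at the first vertex of that subpath, the score of $t$ is within $2/b$ of the maximum.

Suppose first that we use $Y'$ in place of $Y$. By Lemma 1.6, the number of such terminals exceeds $m$ with probability at most $(1-e^{-4})^m$, so its second moment is $O(1)$. The sum over the subpaths thus has second moment $O(b^2)$.

Finally, $Y$ and $Y'$ differ at level $j$ with probability at most $ke^{-4b^2}\le k^{-3}$, and $N(P)\le k$ always holds. This proves item 4 and the theorem. ∎

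## 4 Bridges between Cells

In this section we fix an outcome of Theorem 3.1. The symbols $f$ and $R$, and the term root path, always refer to this forest $F$.

**Definition 4.1 (Core and Candidate).** A vertex $v\in V_i$ is *far* if $R(v)\ge16\rho_i$. The *core* of a piece that has a far vertex is its subpath from the first far vertex to the last one. We denote the ends of the core by $x$ and $y$, where $R(x)\le R(y)$. The piece is a *candidate* if $f(x)\ne f(y)$.

The next theorem modifies the partition so that most candidates receive a cheap route, while all existing adjacencies are essentially retained.

**Theorem 4.1 (Bridges).** *There are a random terminal partition with minor $H$, random variables $\xi(v)\ge0$ for $v\in V$, and for each candidate an event that it is* spanned, *such that the following hold.*

1. *$\mathbb E\,\xi(v)=O(\rho(v))$ for every vertex $v$, and every edge $uv$ of $G$ satisfies*
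$$d_H(f(u),f(v))\le d_G(f(u),f(v))+\xi(u)+\xi(v).$$
2. *For every candidate $P$ of level $i$, whose core has ends $x,y$,*
$$\mathbb E\big[d_H(f(x),f(y))\cdot\mathbf 1_{P\text{ is spanned}}\big]=O(b\rho_i).$$
3. *For every level $i$, summing over its candidates,*
$$\sum_P\mu(P)\Pr[P\text{ is not spanned}]=O\big((m_i+W_i)/b^2\big).$$

We prove it in Sections 4.1 and 4.2, and deduce Theorem 1.5 in Section 4.3.

### 4.1 Construction of the Bridges

For a candidate $P$, let $\lambda(P):=\min\{\lambda(x),\lambda(y)\}$, which is at least $\mu(P)$. Sample each candidate independently with probability
$$p_P:=\varepsilon\,\frac{\mu(P)}{\lambda(P)},\qquad\text{where }\varepsilon:=b^{-3}.$$
Let $S_i$ be the set of sampled candidates of level $i$.

**Lemma 4.2.** *If $Q$ is a path in $G[V_i]$ of length at most $L\rho_i$, then the expected number of sampled cores that meet $Q$ is at most $(L+1)\varepsilon$.*

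*Proof.* After splitting $Q$ at length $\rho_i$, it suffices to prove the bound $\varepsilon$ when $Q$ has length at most $\rho_i$. Let $M$ be the total mass of the candidates whose cores meet $Q$. Both ends of each such core are within $d_i$-distance $2\rho_i$ of every vertex of $Q$. Hence $\lambda(P)\ge M$ for each of these candidates, and their probabilities $p_P$ sum to at most $\varepsilon$. ∎

The *support* of a level-$i$ candidate consists of its core, together with the parts of the root paths of $x$ and $y$ that lie in $V_i$. A *bridge* is a sampled candidate whose support meets no other sampled core. In particular, the cores of the bridges are pairwise disjoint.

For each bridge, let $x^*$ be the vertex of its core that is closest to the root on the root path of $x$. Define $y^*$ in the same way for $y$. We redirect the parent pointer of every core vertex other than $x^*$ along the core toward $x^*$. All other pointers remain unchanged.

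**Lemma 4.3.** *The new pointers form a spanning forest rooted at $T$, in which every vertex $v$ has depth at most $42b\,\rho(v)$.*

*Proof.* Follow the new pointers from $v\in V_i$. We move along the root path of $v$ until we leave $V_i$ or meet the core of a bridge. In the latter case, we move along the core to $x^*$, and then along the root path of $x^*$. By the definitions of a bridge and of $x^*$, we meet no further core before leaving $V_i$.

We thus reach a lower level after length at most $(10b+1+10b)\rho_i\le21b\rho_i$. Summing over the levels proves the lemma. ∎

Let $f'$ be the terminal partition of the new forest, and set $H:=H_{f'}$. Observe that $f'$ is constant on the core of every bridge. Define
$$\xi(v):=2\,d_H(f'(v),f(v)).$$
Let $\Delta(v)$ be the sum of $\rho_j$ over all sampled cores that meet the root path of $v$, where $j$ is the level of the core.

**Lemma 4.4.** *Every vertex $v$ satisfies $\xi(v)\le188\,b\,\Delta(v)$.*

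*Proof.* We use induction along the root path, the case of a terminal being trivial. If $v$ is not on the core of a bridge, then $\xi(v)$ equals the value of $\xi$ at its parent.

Otherwise, let $j$ be the level of this bridge. Let $u$ be the vertex of its core that is closest to the root on the root path of $v$, and let $u'$ be the parent of $u$ in $F$. Then $f'(v)=f'(u)$. Since $uu'$ is an edge of $G$, Lemma 4.3 and the bound $\ell(uu')\le R(u)$ give
$$d_H(f'(u),f'(u'))=d_G(f'(u),f'(u'))\le(42+10+42)\,b\rho_j .$$
The root path of $u'$ avoids this core, so $\Delta(u')\le\Delta(v)-\rho_j$. Since also $f(u')=f(v)$, the induction hypothesis for $u'$ completes the proof. ∎

### 4.2 Proof of Theorem 4.1

**Existing adjacencies.** The part of a root path that lies in $V_j$ has length at most $10b\rho_j$. By Lemma 4.2, the cores of level $j$ contribute $O(b\varepsilon\rho_j)$ to $\mathbb E\,\Delta(v)$. Hence Lemma 4.4 gives
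$$\mathbb E\,\xi(v)=O(b^2\varepsilon\,\rho(v))=O(\rho(v)).$$

Suppose that $f'(u)$ and $f'(v)$ are equal or adjacent in $H$. Then $d_H(f'(u),f'(v))=d_G(f'(u),f'(v))$. Using the triangle inequality in both metrics, and $d_G\le d_H$, we get
$$d_H(f(u),f(v))\le d_G(f(u),f(v))+\xi(u)+\xi(v). \tag{5}$$
This applies to every edge $uv$, and proves item 1.

**The cost of a bridge.** Condition on $S_i$, which determines the bridges of level $i$. Consider one of them, and let $x'$ and $y'$ be the parents of $x^*$ and $y^*$ in $F$.

The core belongs to the new cell of $x'$, and $y'$ is adjacent to the core. Hence (5) applies to $x'$ and $y'$, for which $f(x')=f(x)$ and $f(y')=f(y)$.

The root paths of $x'$ and $y'$ meet no sampled core of level $i$, and the samples at lower levels are independent of $S_i$. Thus $\mathbb E[\xi(x')+\xi(y')\mid S_i]=O(\rho_i)$. Since $d_G(f(x),f(y))\le2R(y)+\rho_i$ and $y$ is far, we conclude that
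$$\mathbb E\,[d_H(f(x),f(y))\mid S_i]=O(R(y)). \tag{6}$$

**Classes.** A candidate of level $i$ belongs to the *class* $(\sigma,r)$ if
$$\sigma\le\lambda(P)<2\sigma\qquad\text{and}\qquad r\le R(y)/\rho_i<r+1,$$
where $\sigma$ is an integer power of $2$ and $r$ is an integer. Note that $16\le r\le10b$. By item 2 of Theorem 3.1, for every candidate in this class,
$$f(x)\in A:=\{t:\ w_{i,t}\ge\sigma e^{9b}\},\qquad f(y)\in B:=\{t:\ w_{i,t}\ge\sigma e^{(r-7)b}\}.$$
We view these candidates as the edges of a bipartite multigraph between disjoint copies of $A$ and $B$.

Set $h:=\lfloor2b/r\rfloor+1$. A candidate is *spanned* if its two endpoints in this multigraph are joined by a path of fewer than $4h$ bridges of its class. Both this event and the path are determined by $S_i$. By (6), the conditional expected cost of the path is $O(hr\rho_i)$. Since $hr\le12b$, item 2 follows.

**Counting bridges.** Fix an order on the candidates of a class. Call a bridge *essential* if its endpoints are not joined by a path of fewer than $4h$ earlier bridges of the class.

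**Claim 4.5.** *A class has at most $|A|+\Gamma|B|$ essential bridges, where $\Gamma:=\lceil e^{br/2}\rceil$.*

*Proof.* The essential bridges contain no cycle of length at most $4h$, because the last edge of such a cycle would not be essential.

Assume toward contradiction that there are more than $|A|+\Gamma|B|$ of them. Repeatedly delete vertices of $A$ of degree at most $1$ and vertices of $B$ of degree at most $\Gamma$. Some edge survives.

In what remains, at least $\Gamma^h$ non-backtracking walks of length $2h$ start at any given vertex of $B$. They end at distinct vertices of $B$, since there are no short cycles. But $\Gamma^h\ge e^{brh/2}>e^{b^2}\ge k$, a contradiction. ∎

**Most candidates are spanned.** For a candidate $P$ of level $i$, let $\mathcal E_P$ be the event that both of the following hold:

- no core in $S_i\setminus\{P\}$ meets the support of $P$;
- $P$ would not be spanned if the sample were $S_i\setminus\{P\}$.

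This event is independent of whether $P$ is sampled.

Suppose that $\mathcal E_P$ holds and $P$ is sampled. Then $P$ is a bridge. Every other bridge is also a bridge of the sample $S_i\setminus\{P\}$, and hence $P$ is essential. Within a class we have $p_P\ge\varepsilon\mu(P)/(2\sigma)$, so Claim 4.5 yields
$$\sum_{P\text{ in the class}}\mu(P)\Pr[\mathcal E_P]\le\frac{2\sigma}{\varepsilon}\big(|A|+\Gamma|B|\big).$$

For every $K>0$, summing over the powers of two $\sigma$ gives
$$\sum_\sigma\sigma\cdot|\{t:\ w_{i,t}\ge\sigma K\}|\le 2W_i/K .$$
The classes with a given $r$ therefore contribute at most
$$\frac{4W_i}{\varepsilon}\Big(e^{-9b}+2e^{br/2}e^{-(r-7)b}\Big)\le\frac{12\,e^{-b}\,W_i}{\varepsilon},$$
where we used $r\ge16$. There are at most $10b$ values of $r$, and so
$$\sum_P\mu(P)\Pr[\mathcal E_P]=O(b^4e^{-b}W_i)=O(W_i/b^2).$$

Finally, if $P$ is not spanned, then one of three things happens: $P$ is sampled, another sampled core meets its support, or $\mathcal E_P$ holds. The first has probability at most $\varepsilon$. The support is a union of three paths of length $O(b\rho_i)$, so by Lemma 4.2 the second has probability $O(b\varepsilon)=O(1/b^2)$. This proves item 3 and the theorem. ∎

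### 4.3 Proof of Theorem 1.5

Draw the forest of Theorem 3.1, and then the minor $H$ of Theorem 4.1. We bound $d_H(s,t)$ by the triangle inequality along $Q_{st}$. Each piece $P$, with ends $u$ and $v$, contributes $\operatorname{cost}(P):=d_H(f(u),f(v))$. Each remaining edge $uv$ of $Q_{st}$ contributes $d_H(f(u),f(v))$.

**Edges outside the pieces.** By item 1 of both theorems, every edge $uv$ of $G$ satisfies
$$\mathbb E\,[d_H(f(u),f(v))\mid F]\le\ell(uv)+O(b)\,(\rho(u)+\rho(v)). \tag{7}$$
Every piece is incident to two of the remaining edges of its path. Their total expected contribution, weighted by $\mu$, is thus at most $D+O(b)\Lambda$.

**Pieces.** Fix an outcome of Theorem 3.1, and let $P$ be a piece of level $i$. Consider a subpath of $P$, with ends $u'$ and $v'$, on which all depths are at most $R_0$. Its image under $f$ is a walk, which contains a simple path from $f(u')$ to $f(v')$ with fewer than $N(P)$ edges. Applying item 1 of Theorem 4.1 to these edges gives
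$$d_H(f(u'),f(v'))\le N(P)\,(2R_0+\rho_i)+\Xi. \tag{8}$$
Here $\Xi$ is a sum of at most $2N(P)$ variables $\xi(\cdot)$, at vertices determined by $F$. Hence $\mathbb E\,\Xi=O(N(P)\rho_i)$.

If $P$ has no far vertex, we apply (8) to all of $P$ with $R_0=16\rho_i$. Otherwise, we treat its parts separately.

- The vertices before the core, and those after it, are not far. By (8), they cost $O(N(P)\rho_i)$ in expectation.
- The at most two edges of $P$ that leave the core cost $O(b\rho_i)$ in expectation, by (7).
- The core costs nothing if $P$ is not a candidate. If $P$ is spanned, we use item 2 of Theorem 4.1. If it is not, we use (8) with $R_0=10b\rho_i$.

Let $\pi_P$ be the probability that $P$ is not spanned, and set $\pi_P:=0$ if $P$ is not a candidate. Using $bN\le b^3+N^2/b$ and $N\le b+N^2/b$, we obtain that the expected cost over the choice of the bridges is
$$\mathbb E\operatorname{cost}(P)\le O(\rho_i)\big(b+N(P)+b\,N(P)\,\pi_P\big)\le O(\rho_i)\Big(b+\frac{N(P)^2}{b}+b^3\pi_P\Big).$$

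Multiply by $\mu(P)$, sum over all pieces, and apply item 3 of Theorem 4.1. Then take the expectation over the outcome of Theorem 3.1, using its items 3 and 4. This gives
$$\mathbb E\sum_P\mu(P)\operatorname{cost}(P)\le O(b)\sum_i\rho_i\,(m_i+\mathbb E\,W_i)=O(b)\,\Lambda .$$
Since $\Lambda\le7D$ by Lemma 2.1, Theorem 1.5 follows, and with it Theorem 1.2. ∎

## 5 A Matching Lower Bound

In this section we prove Theorem 1.3. The idea is that a minor of small expected distortion would give a short description of most elements of the cycle space of a high-girth graph.

**Construction.** We may assume that $k$ is large. Set $g:=\lfloor\log_2k\rfloor-1$ and $M:=\lfloor\sqrt g\rfloor$. By Erdős and Sachs [ES63], there is a connected $3$-regular graph $G_0$ with girth at least $g$ and $n\le2^{g+1}\le k$ vertices.

As in [CT24], give the edges of $G_0$ unit length, and attach to each vertex $v$ a new terminal $t_v$ by an edge of length $M$. To reach exactly $k$ terminals, attach the missing ones as leaves to one existing terminal. They do not affect other distances in any terminal minor, and we ignore them.

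A terminal minor $H$ of this network $G$ has at most $|E(G)|=5n/2$ edges. Associate with each edge $t_ut_v$ of $H$ a shortest $u$–$v$ path in $G_0$, called its *image*. The length of the edge is at least $2M$ plus the length of its image. We view paths as vectors in $\mathbb F_2^{E(G_0)}$.

**Analysis.** The cycle space of $G_0$ has $2^{n/2+1}$ elements. Each element $z$ is a vertex-disjoint union of cycles, each of length at least $g$. Cut these cycles into at most $n/M+n/g\le2n/M$ *segments*, each with at most $M$ edges. Define
$$C_H(z):=\sum d_H(t_u,t_v),$$
where the sum is over the segments of $z$, and $u,v$ are the ends of the segment. The corresponding sum in $G$ is at most $(2n/M)\cdot3M=6n$.

Suppose that some distribution has expected distortion $q$. By averaging and Markov's inequality, there is a minor $H$ for which at least $2^{n/2}$ elements $z$ satisfy $C_H(z)\le12qn$. Fix such $z$.

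Call a segment *cheap* if $d_H(t_u,t_v)<g/2$. In this case, the images of the edges on a shortest $t_u$–$t_v$ path in $H$ form, together with the segment, a closed walk of length less than $g$. The sum of this walk over $\mathbb F_2$ is an even subgraph with fewer than $g$ edges, and is therefore empty. A cheap segment thus equals the sum of these images.

Every edge of $H$ has length at least $2M$, so the cheap segments use at most $6qn/M$ images in total. There are at most $24qn/g$ other segments, and together they contain at most $24qnM/g\le24qn/M$ edges of $G_0$.

Hence $z$ is a sum of at most $30qn/M$ vectors from a fixed list of at most $4n$ vectors, namely the images and the single edges of $G_0$. If $q\le M/1000$, the number of such sums is at most
$$\sum_{j\le0.03n}\binom{4n}{j}\le\Big(\frac{4e}{0.03}\Big)^{0.03n}<2^{n/2},$$
a contradiction. Therefore $q>M/1000=\Omega(\sqrt{\log k})$, and Theorem 1.3 follows. ∎
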